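\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{importedtheorem}[theorem]{Imported theorem}

\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\overline{\mathbb E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\tb}{\tilde b}

\title{A Nearly Linear Lower Bound For Property B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
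\maketitle

\begin{abstract}
A hypergraph has Property B if its vertices can be colored red and blue with no monochromatic edge. Let $m(n)$ be the least number of edges of an $n$-uniform hypergraph without this property. Erd\H{o}s and Lov\'asz conjectured in 1975 that $m(n)$ has order $n2^n$. The best published lower bound, proved by Radhakrishnan and Srinivasan in 2000, has order $\sqrt{n/\log n}\,2^n$.

We color almost all vertices at random and study the edges that can prevent a monochromatic edge from being repaired. The analysis uses an auxiliary law under which a few vertices of such an edge come late together in a random order. The edge is selected with small vertex marginals, and the law costs only $O(\log n)$ in relative entropy. Averaging this cost over time shows that the vertices of a blue edge are rarely much harder to recolor than the number of red edges would suggest.

We prove that $m(n)\ge n^{1-o(1)}2^n$. This establishes the lower bound conjectured by Erd\H{o}s and Lov\'asz up to a factor $n^{o(1)}$. The coloring can be found in randomized polynomial time.
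\end{abstract}

\section{Introduction}\label{sec:intro}

How many edges does an $n$-uniform hypergraph need before every red--blue coloring of its vertices has a monochromatic edge? Erd\H{o}s and Hajnal~\cite{EH} asked for this minimum, denoted $m(n)$, and it has served as a benchmark for the probabilistic method ever since. Erd\H{o}s~\cite{E63,E64} proved that $2^{n-1}\le m(n)=O(n^22^n)$, using a random coloring for the lower bound and a random hypergraph for the upper bound. Erd\H{o}s and Lov\'asz~\cite{EL} proposed $n2^n$ as the true order. The strongest lower bounds start from a random coloring and then repair it. In this way Beck~\cite{Beck78} obtained $n^{1/3-o(1)}2^n$, and Radhakrishnan and Srinivasan~\cite{RS} obtained $\Omega(\sqrt{n/\log n}\,2^n)$.

The obstacle to a repair is easy to describe. To fix a blue edge $f$, we would like to turn one of its vertices $z$ red. This creates a red edge exactly when some edge has $z$ as its only blue vertex. We call such an edge \emph{critical} for $z$, after the critical clauses of Paturi, Pudl\'ak, and Zane~\cite{PPZ}. If there are $k2^n$ edges, then a random coloring has $k$ blue edges on average, and the vertices of each have $O(k)$ critical edges on average. Markov's inequality therefore excludes a blue edge with all $n$ vertices blocked only when $k^2$ is small compared with $n$. The average number of critical edges, however, stays below $n$ until $k$ is of order $n$.

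This paper asks whether the average describes the worst case: can a random coloring be repaired in every hypergraph with $k\le n^{1-\eps}$? The difficulty is that critical edges may appear in large correlated groups. Such a group would produce many red edges if $f$ were colored at random, so one would like to discard it as atypical. But if every edge of the group meets $f$, then coloring $f$ blue hides the group completely. We must show that this kind of hiding is rare, without any assumption on how edges intersect.

Our approach has a parallel in the analysis of the PPSZ satisfiability algorithm. Scheder~\cite{Scheder} studies a uniformly random order through an auxiliary law that correlates the positions of variables in a critical clause, and pays for this law in relative entropy. Jiang and Cai~\cite{JC} choose the correlated sets at random, with bounded size and equal marginals, and compare gains with losses after averaging. We use an auxiliary law for the sets in which other edges meet $f$. The coloring procedure itself stays uniform.

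\subsection{Our results}

\begin{theorem}[Property B]\label{thm:main}
For every $\eps>0$ there is an integer $n_0$ such that, for $n\ge n_0$, every $n$-uniform hypergraph with at most $n^{1-\eps}2^n$ edges is $2$-colorable. Equivalently,
\[
 m(n)\ge n^{1-o(1)}2^n .
\]
\end{theorem}

The procedure behind the theorem has three steps. It colors all but a fraction $(4\ln n)/n$ of the vertices at random, gives each remaining vertex that is at high risk from one color the other color, and finishes with the local lemma.

\begin{corollary}[Finding the coloring]\label{cor:alg}
Under the hypotheses of Theorem~\ref{thm:main}, a proper coloring can be found in expected time polynomial in the size of the hypergraph.
\end{corollary}

The table lists the lower bounds on $m(n)/2^n$.
\begin{center}
\small
\begin{tabular}{@{}lc@{}}
\toprule
source & lower bound on $m(n)/2^n$\\
\midrule
Erd\H{o}s~\cite{E63} & $1/2$\\
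Beck~\cite{Beck78} & $n^{1/3-o(1)}$\\
Radhakrishnan and Srinivasan~\cite{RS} & $\Omega(\sqrt{n/\log n})$\\
this work & $n^{1-o(1)}$\\
\bottomrule
\end{tabular}
\end{center}
The exponent $1$ is the one predicted by Erd\H{o}s and Lov\'asz. We do not remove the factor $n^{o(1)}$, and we do not improve the upper bound $O(n^22^n)$, so their full conjecture remains open.

\subsection{Overview of the analysis}

The main step is a blocking estimate. Informally, if a random coloring has $X$ red edges, then it is very unlikely that a blue edge has $n^{1-\eta}$ vertices whose critical edges have weight at least $n^{\delta-1}X$ each. We argue by contradiction, using three ideas.

The first idea is to look at the obstruction from the red side. We subsample the edges so that no red edge remains, and then recolor the offending blue edge $f$ at random. Many red edges appear, and each of them meets $f$. We call the intersection its \emph{trace}. Consider an observer who does not know $f$ and assigns to each vertex its conditional probability of lying in $f$. If the observer sees one of the new red edges, then these probabilities sum to at least one on that edge.

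The second idea is to select a red edge $g$ whose trace is as large as possible, subject to caps on the vertex marginals. Once its trace is disclosed, the rest of $g$ is known to avoid $f$. Disclosing a bounded number of vertices thus removes a unit of conditional probability from $g$. The recoloring says very little about $f$, and the caps let us hide the trace among random vertices of $f$. As a result, a constant amount is removed even for an observer who never sees the recoloring.

The third idea limits this effect by entropy. We expose the vertices in random order over a period in which the unexposed set shrinks by a power of $n$. The entropy spent in this period is $O(\log n)$, so its rate is bounded at a typical time. Hence the vector of removed probabilities has bounded Euclidean norm, and so does the predictable part of the indicator of $g$. We then build $L$ observers, each of whom asks about the vertices suspected by the earlier ones. Their $L$ vectors are nearly orthogonal, yet each has inner product $\Omega(1)$ with the same bounded vector. This is impossible for large $L$.

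Section~\ref{sec:prelim} collects the reductions and entropy tools. Section~\ref{sec:analysis} states the blocking estimate and derives Theorem~\ref{thm:main} and Corollary~\ref{cor:alg}. Appendix~\ref{app:blocking} proves the blocking estimate.

\subsection{Related work}

Pluh\'ar~\cite{Pluhar} analyzed greedy coloring in a random order, and Cherkashin and Kozik~\cite{CK} showed that this procedure recovers the bound of~\cite{RS}. Their proof counts pairs of edges with one common vertex, which leads to the square root described above. The bound of~\cite{RS,CK} is the closest earlier result to ours. For edges of arbitrary sizes at least $n$, Duraj, Gutowski, and Kozik~\cite{DGK} proved colorability when $\sum_e2^{-|e|}$ is at most a small multiple of $\log n$; see also~\cite{RS21,RK}. We do not treat that setting. Completing a random partial coloring by the local lemma goes back to Beck~\cite{Beck91}.

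Our marginal-controlled selection resembles that of~\cite{JC}. Besides the change of measure of~\cite{Scheder}, we borrow several known tools. Lemma~\ref{lem:pin} is a form of the pinning lemma of Montanari~\cite{Montanari} and of Raghavendra and Tan~\cite{RT}. Lemma~\ref{lem:plant} is the second-moment calculation for a planted set, as used in~\cite{MNSZ}. Bounding a sum of squared biases by entropy follows~\cite{IMR}, and passing from information to Hellinger distance follows~\cite{BJKS}. Our contribution is the blocking estimate, including the selection of largest traces and the sequence of observers, and its application to coloring.

\section{Preliminaries}\label{sec:prelim}

Edge families may contain repeated sets. Entropies use natural logarithms, and $n$ is always sufficiently large in terms of the fixed parameters.

\subsection{Reducing the number of vertices}

\begin{lemma}\label{lem:hash}
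It suffices to prove Theorem~\ref{thm:main} for $0<\eps<1$ and for families $E$ on $n^4$ vertices such that
\begin{equation}\label{eq:reduced}
 n/2\le|e|\le n\quad(e\in E),\qquad \sum_{e\in E}2^{-|e|}\le k:=4n^{1-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Map the vertices independently and uniformly to a set of size $n^4$. A proper coloring of the image pulls back to a proper coloring. When the images of the vertices of an edge are exposed one at a time, each repeats an earlier image with probability at most $n^{-3}$. So the number $X$ of repetitions satisfies $\E2^X\le(1+n^{-3})^n\le2$ and $\Pr[X\ge n/2]\le2^nn^{-3n/2}$. Markov's inequality and a union bound give~\eqref{eq:reduced} with probability at least $1/2-o(1)$.
\end{proof}

\subsection{Change of measure}

For $x,y\ge0$ put $d(x,y)=(\sqrt x-\sqrt y)^2$. This function is jointly convex, $\sqrt d$ satisfies the triangle inequality, and
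\begin{equation}\label{eq:d-square}
 (x-y)^2\le4\,d(1-x,1-y)\qquad(0\le x,y\le1).
\end{equation}
We use the chain rule and convexity of relative entropy, Pinsker's inequality, and the standard bound
\begin{equation}\label{eq:hellinger}
 \KL(P\|Q)\ge\sum_x d\bigl(P(x),Q(x)\bigr).
\end{equation}
A random subset $A$ of an $N$-element set can be described by its size and its elements, so
\begin{equation}\label{eq:set-entropy}
 H(A)\le(1+\E|A|)\ln(N+1).
\end{equation}

The first lemma says that, after random membership queries, a small amount of further information hardly changes the marginals.

\begin{lemma}[Random queries]\label{lem:pin}
Let $F$ be a random subset of an $N$-element set $V$, and let $\cB,\cC$ be random variables. Independently of these, choose $r$ uniformly from $\{0,\dots,R-1\}$ and independent uniform vertices $v_1,\dots,v_R$. Let $\cO$ consist of $\cB$, $r$, and the pairs $(v_i,\one[v_i\in F])$ for $i\le r$. Then
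\[
 \E\sum_{u\in V}d\bigl(\Pr[u\in F\mid\cO,\cC],\Pr[u\in F\mid\cO]\bigr)\le\frac NR\,I(F;\cC\mid\cB).
\]
\end{lemma}

\begin{proof}
Given $\cB$, all $R$ queries together carry at most $I(F;\cC\mid\cB)$ information about $\cC$. By the chain rule, their average contribution is $N^{-1}\sum_uI(\one[u\in F];\cC\mid\cO)$. Apply~\eqref{eq:hellinger} to each term.
\end{proof}

The second lemma says that a few sets with small marginals can be hidden in a random set.

\begin{lemma}[Planting]\label{lem:plant}
Let $A_1,\dots,A_M$ be independent random subsets of a finite set $F$, each of size at most $j$, with $\Pr[z\in A_i]\le\mu$ for all $z,i$. Let $\Pi^0$ be an independent subset containing each element independently with probability $p$. Then the law of $\Pi^0\cup A_1\cup\dots\cup A_M$ has relative entropy at most $jM^2\mu p^{-j}$ with respect to the law of $\Pi^0$.
\end{lemma}

\begin{proof}
Let $A=\bigcup_iA_i$, and let $A'$ be an independent copy. The density at $\Pi$ is $\E_A\bigl[p^{-|A|}\one[A\subseteq\Pi]\bigr]$, and its second moment is $\E p^{-|A\cap A'|}$. Given $A'$, the sets $A_i$ meet $A'$ independently, each with probability at most $jM\mu$. The second moment is therefore at most $(1+jM\mu p^{-j})^M$. By Jensen's inequality, its logarithm bounds the relative entropy.
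\end{proof}

\subsection{The local lemma}

\begin{importedtheorem}[Erd\H{o}s--Lov\'asz~\cite{EL}, Moser--Tardos~\cite{MT}]\label{thm:lll}
Consider finitely many events, each determined by a nonempty set of independent random bits. Suppose that, for every event $A$, the probabilities of the events sharing a bit with $A$, including $A$, sum to at most $1/4$. Then some outcome avoids all the events. The resampling algorithm finds one, and its expected number of resamplings is at most the number of events.
\end{importedtheorem}

This is Theorem~1.2 of~\cite{MT} with $x(A)=2\Pr[A]$.

\section{Analysis of Property B}\label{sec:analysis}

\subsection{The blocking estimate}

Suppose that every edge $e$ has a weight $w_e$. Under a coloring $\sigma$, the \emph{load} of a blue vertex $z$ is the total weight of the edges critical for $z$, that is, of the edges whose only blue vertex is $z$.

\begin{proposition}[Blocking estimate]\label{prop:blocking}
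For every integer $C\ge2$ and every $0<\delta<1$ there is $\eta>0$ such that the following holds for all large $n$. Let $E$ be a family of sets of size at most $n$ on at most $n^C$ vertices, with $\sum_{e\in E}2^{-|e|}\le n^C$ and weights $0\le w_e\le1/2$. Call a coloring \emph{jammed} if
\begin{enumerate}
\item the red edges have total weight at most $1$, and
\item some blue edge contains at least $n^{1-\eta}$ vertices of load at least $n^{\delta-1}$.
\end{enumerate}
Then a uniformly random coloring is jammed with probability at most $n^{-C}$.
\end{proposition}

The proof is in Appendix~\ref{app:blocking}. For the rest of this section, let $E$ be as in Lemma~\ref{lem:hash}. Take $\eta$ from the proposition with $C=7$ and $\delta=\eps/3$, and set
\[
 s=\lceil7/\eta\rceil,\qquad s_0=20s^2,\qquad q=\frac{4\ln n}{n}.
\]

\subsection{The random restriction}

A random restriction $\xi$ leaves each vertex \emph{free} with probability $q$ and otherwise colors it uniformly, independently for all vertices. Let $S$ be the set of free vertices. An edge is \emph{red-live} if it has no blue vertex, and \emph{blue-live} if it has no red vertex. The \emph{risk} of an edge $e$ is $2^{-|e\cap S|}$.

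\begin{lemma}\label{lem:regular}
With probability at least $4/5-o(1)$, the restriction is \emph{regular}, meaning that:
\begin{enumerate}
\item[(R1)] for each color, the live edges have total risk at most $10k$;
\item[(R2)] $\sum_e2^{-|e\setminus S|}\le n^6$, and each color has at most $n^6$ live edges;
\item[(R3)] every live edge has more than $s_0$ and at most $14\log_2n$ free vertices;
\item[(R4)] a red-live edge and a blue-live edge share at most $10$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
The expected total risk for each color is at most $k$. Each quantity in (R2) has expectation $\sum_e((1+q)/2)^{|e|}\le kn^4\le n^5$. Markov's inequality handles (R1) and (R2).

For one color, the expected number of live edges with at most $s_0$ free vertices is at most
\[
 k\sum_{i\le s_0}(2qn)^i(1-q)^{n/2-s_0}=kn^{-2+o(1)}=o(1).
\]
The expected sum of $2^{|e\cap S|}$ over its live edges is at most $k(1+3q)^n\le n^{13}$. This gives (R3).

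If $|e\cap f|=i$, then $e$ is red-live and $f$ is blue-live with probability
\[
 q^i\Bigl(\frac{1+q}2\Bigr)^{|e|+|f|-2i}\le2^{-|e|-|f|}n^8(4q)^i.
\]
The sum over pairs with $i\ge11$ is at most $n^{10}(4q)^{11}=o(1)$.
\end{proof}

\subsection{Heavy vertices}

A free vertex is \emph{red-heavy} if the red-live edges containing it have total risk greater than $n^{-\eps/2}$. Blue-heavy vertices are defined symmetrically.

\begin{lemma}\label{lem:heavy}
The probability that $\xi$ is regular and some blue-live edge contains $s_0$ red-heavy vertices is $o(1)$. The same holds with the colors exchanged.
\end{lemma}

\begin{proof}
Call a restriction \emph{tame} if its red-live edges have total risk at most $10k$, it has at most $n^6$ blue-live edges, and $\sum_e2^{-|e\setminus S|}\le n^6$. Call a blue vertex $z$ \emph{loaded} if the edges whose only blue vertex is $z$ have total risk greater than $n^{-\eps/2}$. Let $\lambda_f$ count the loaded vertices of $f$.

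Fix $S$ with $\sum_e2^{-|e\setminus S|}\le n^6$. Apply Proposition~\ref{prop:blocking} to the sets $e\setminus S$ with weights $2^{-|e\cap S|}/(10k)$. Loaded vertices have load at least $n^{-\eps/2}/(10k)\ge n^{\eps/3-1}$. Averaging over $S$ gives
\begin{equation}\label{eq:loaded}
 \Pr\bigl[\xi\text{ is tame and some blue-live }f\text{ has }\lambda_f\ge n^{1-\eta}\bigr]\le n^{-7}.
\end{equation}

Now suppose that $\xi$ is regular and a blue-live edge $f$ contains $s_0$ red-heavy vertices. Choose a uniform $s$-subset $T$ of these. Given $z\in T$, a red-live edge through $z$ meets $T\setminus\{z\}$ with probability at most $9s/s_0$, by (R4). Thus such edges carry at least half of the red risk at $z$ with probability at most $18s/s_0$. Since $18s^2/s_0<1$, we can fix $T$ so that this happens for no $z\in T$.

Let $\xi'$ be obtained by coloring $T$ blue. It is tame and has the same blue-live edges as $\xi$. An edge meeting $T$ in exactly one vertex has its risk doubled, so every vertex of $T$ is loaded in $\xi'$. The pair $(\xi',T)$ determines $\xi$, and $\Pr[\xi]=(2q/(1-q))^s\Pr[\xi']$. By~\eqref{eq:loaded}, the probability in the lemma is at most
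\[
 (3q)^s\,\E\Bigl[\one[\text{tame}]\sum_{f\text{ blue-live}}\lambda_f^s\Bigr]
 \le(12\ln n)^s\,n^6\bigl(n^{-\eta s}+n^{-7}\bigr)=o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:regular} and~\ref{lem:heavy}, with probability at least $4/5-o(1)$ the restriction is regular and every live edge has fewer than $s_0$ vertices that are heavy for the opposite color. Fix such a restriction. Color the red-heavy vertices blue, and color the remaining blue-heavy vertices red.

Consider a red-live edge that still has no blue vertex. Its newly colored vertices are blue-heavy, so there are fewer than $s_0$ of them. By (R3) it still has a free vertex, and its risk has grown by a factor of at most $2^{s_0}$. The same holds for a blue-live edge that still has no red vertex.

Color the remaining free vertices uniformly. For each edge that is still live in a color, consider the event that it receives that color throughout. No remaining free vertex is heavy, so the events involving one such vertex have total probability at most $2^{s_0+1}n^{-\eps/2}$. Every event involves at most $14\log_2n$ vertices. Theorem~\ref{thm:lll} applies and gives a proper coloring.
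\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
The map of Lemma~\ref{lem:hash} and the restriction above each succeed with probability bounded away from zero, and their properties can be checked in polynomial time. Repeat each until it succeeds, and finish with the algorithm of Theorem~\ref{thm:lll}.
\end{proof}

\appendix
\section{Proofs for the blocking estimate}\label{app:blocking}

Fix $C$ and $\delta$, and put
\[
 J=\lceil16C/\delta\rceil,\qquad \eta=\frac{\delta}{100J^24^J}.
\]
By adding isolated vertices, assume that the vertex set $V$ has size $N$ with $n^2\le N\le n^C$. Suppose, for a contradiction, that jammed colorings have probability greater than $n^{-C}$.

A large integer $L$ will be chosen at the end, independently of $n$. Constants in $O(\cdot)$ depend only on $C$ and $\delta$. The $o(1)$ terms and the threshold on $n$ may also depend on $L$.

\subsection{The base law and traces}

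Let $U$ be the uniform law on colorings. For each jammed coloring choose one witnessing blue edge, and let $\Omega_f$ be the set of colorings for which $f$ is chosen. Discard $\Omega_f$ if $U(\Omega_f)<2^{-|f|-1}n^{-2C}$. The remaining colorings have measure at least $n^{-C}/2$. The \emph{base law} $P_0$ is the following experiment.
\begin{enumerate}
\item Choose $\sigma$ uniformly from the remaining colorings, and let $f$ be its chosen edge.
\item Obtain $\sigma'$ from $\sigma$ by recoloring the vertices of $f$ uniformly.
\item Make each edge $e$ \emph{active} independently with probability $w_e$. Write $\alpha$ for the set of active edges.
\item Choose independent uniform vertices $u_1,u_2,\dots,u_{t_1}$, where $t_1$ is defined below.
\end{enumerate}
Write $\omega=(f,\sigma',\alpha,(u_t)_t)$. We recover $\sigma$ from $\omega$ by coloring $f$ blue. Let $Q_0$ be the law in which $f$ keeps its distribution, $\sigma'$ is uniform and independent of $f$, and steps 3 and 4 are unchanged. The discarding rule gives
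\begin{equation}\label{eq:density}
 P_0(\omega)\le2n^{2C}Q_0(\omega),\qquad P_0(\sigma)\le2n^CU(\sigma).
\end{equation}

At step $t$, the \emph{symbol} $(u_t,\sigma(u_t))$ becomes public. Let $\cF_t$ be the list of the first $t$ symbols, and let $S_t=V\setminus\{u_1,\dots,u_t\}$. For $1\le j\le J+1$ set
\[
 t_j=\lfloor(\delta/2-j\eta)N\ln n\rfloor,\qquad
 \rho_j=(1-1/N)^{t_j}=(1+o(1))\,n^{-\delta/2+j\eta}\le n^{-\delta/4}.
\]
The times $t_j$ decrease with $j$. A fixed set of $i$ vertices lies in $S_{t_j}$ with probability $(1-i/N)^{t_j}\le\rho_j^i$.

A \emph{candidate} is an active edge $e$ that is red under $\sigma'$. Its \emph{trace} is $e\cap f$, and it is \emph{visible at time $t$} if its trace lies in $S_t$. Call $\omega$ \emph{clean} if every candidate has a nonempty trace and every candidate visible at time $t_{J+1}$ has a trace of size at most $J$.

The candidates with empty trace are the active edges that are red under $\sigma$. Since $1-w\ge4^{-w}$ for $0\le w\le1/2$, there are none with probability at least $1/4$. By~\eqref{eq:density}, the size condition fails with probability at most $2n^{3C}n^{-\delta J/4}=o(1)$. Hence $\omega$ is clean with probability at least $1/4-o(1)$.

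\subsection{Selections with small marginals}

A \emph{$j$-selection} is a function $\gamma(\omega,e)\ge0$ with the following properties. First, $\sum_e\gamma(\omega,e)\le1$. Second, $\gamma(\omega,e)>0$ only if $\omega$ is clean and $e$ is a candidate, visible at time $t_j$, whose trace has size at least $j$. Third, the marginals $\gamma_z(\omega)=\sum_{e:\,z\in e\cap f}\gamma(\omega,e)$ satisfy
\begin{equation}\label{eq:caps}
 \gamma_z(\omega)\le\mu_j:=n^{-\delta/4^j},\qquad
 \E_{P_0}[\gamma_z\mid f,\cF_{t_j}]\le\nu_j:=n^{-1+\delta/2+j\eta}
\end{equation}
for every vertex $z$. The \emph{mass} of the selection is $\E_{P_0}\sum_e\gamma(\omega,e)$.

\begin{lemma}[An equal-marginal start]\label{lem:start}
There is a $1$-selection of mass at least $1/20$.
\end{lemma}

\begin{proof}
As a function of $\sigma$, choose $K=\lceil n^{1-\eta}\rceil$ vertices of $f$ of load at least $n^{\delta-1}$. Note that $K\rho_1=(1+o(1))n^{1-\delta/2}$. For a chosen vertex $z$, let $\pi_z\ge n^{\delta-1}/2$ be the probability, given $\sigma$, that some edge critical for $z$ is active. Suppose that this happens, that $z$ is red under $\sigma'$, and that $z\in S_{t_1}$. Then an active critical edge is a candidate with trace $\{z\}$, visible at time $t_1$. Assign the value $1/(K\rho_1\pi_z)\le\mu_1$ to one such edge.

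Given $\sigma$, every chosen vertex contributes $1/(2K)$ in expectation. Distinct vertices have disjoint sets of critical edges, and their survival events are negatively correlated. The total therefore has mean $1/2$ and variance at most $\mu_1$, so it lies in $[1/4,1]$ with probability $1-o(1)$. Set $\gamma(\omega,\cdot)=0$ if it does not, or if $\omega$ is not clean. The mass is at least $1/16-o(1)$. Finally, the expectation of $\gamma_z$ given $\sigma$ and the sequence $(u_t)$ is at most $1/(2K\rho_1)\le\nu_1$.
\end{proof}

We now pass to the largest trace size that supports a selection.

\begin{lemma}[The auxiliary law]\label{lem:law}
There are an integer $1\le j\le J$, a law $P$ on pairs $(\omega,g)$, a set $Y\subseteq f$ determined by $(f,\cF_{t_{j+1}})$, and a set $Z\subseteq f$ determined by $\omega$, with $|Y|\le J/\nu_{j+1}$ and $|Z|\le J/\mu_{j+1}$, such that the following hold. Write $\tau=g\cap f$.
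\begin{enumerate}
\item[(a)] $P(\omega)=O(P_0(\omega))$.
\item[(b)] With probability one, every candidate has a nonempty trace, and every candidate that is visible at time $t_{j+1}$ and avoids $Y\cup Z$ has a trace of size at most $j$.
\item[(c)] With probability one, $g$ is a candidate visible at time $t_j$, it avoids $Y\cup Z$, and $|\tau|=j$. Moreover, $P(z\in\tau\mid\omega)=O(\mu_j)$ for every $z$.
\item[(d)] If $t\le t_j$ and $\phi\ge0$ is a vector determined by $(f,\cF_t)$ with $\sum_{z\in f}\phi_z\le B$ always, then $\E_P\sum_{z\in\tau}\phi_z=O(\nu_jB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ be the largest index for which some $j$-selection $\gamma$ has mass at least $20^{-j}$. It exists by Lemma~\ref{lem:start}. By the definition of clean, every $(J+1)$-selection vanishes, so $j\le J$.

Choose a $(j+1)$-selection $\gamma^+$ of maximum mass; this is a finite linear program. Let $Z$ and $Y$ be the sets of vertices at which $\gamma^+$ attains the first and the second cap in~\eqref{eq:caps}, respectively. The size bounds follow from $\sum_z\gamma^+_z\le J$. Call $\omega$ \emph{full} if $\sum_e\gamma^+(\omega,e)=1$. Full outcomes have probability less than $20^{-j-1}$. Every clean outcome of positive probability that is not full satisfies (b), since otherwise we could increase $\gamma^+$ on a violating candidate.

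We delete three parts of $\gamma$. Deleting the full outcomes costs mass at most $20^{-j-1}$. Deleting the edges that meet $Y\cup Z$ costs at most $J\nu_j/\nu_{j+1}+J\mu_j/\mu_{j+1}=o(1)$ by~\eqref{eq:caps}, because $Y$ is determined by $(f,\cF_{t_j})$. Last, delete the outcomes whose remaining total is below $20^{-j}/2$. Mass at least $20^{-j}/3$ survives. Let $P(\omega,g)$ be proportional to $P_0(\omega)\gamma(\omega,g)$ on the surviving part. Then
\[
 P(\omega,g)=O\bigl(P_0(\omega)\gamma(\omega,g)\bigr),\qquad P(g\mid\omega)=O\bigl(\gamma(\omega,g)\bigr).
\]
Together with~\eqref{eq:caps}, these give (a), (d), and the marginal bound in (c). Since $S_{t_j}\subseteq S_{t_{j+1}}$, part (b) gives $|\tau|=j$.
\end{proof}

\subsection{The observers}

From now on, probabilities refer to $P$, extended by the random choices below. Put
\[
 F=f\cap S_{t_{j+1}},\qquad p=n^{-4J\eta},\qquad M=\lceil\mu_j^{-1/3}\rceil .
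\]
Lemma~\ref{lem:law}(a) gives $\E|F|=O(\rho_{j+1}n)$. Since $4J^2\eta\le\delta4^{-j}/25$, comparing exponents shows that each of
\begin{equation}\label{eq:small}
 M^2\mu_jp^{-j},\qquad \frac1{p\mu_{j+1}M},\qquad
 \nu_j\Bigl(\frac1{\nu_{j+1}}+p\rho_{j+1}n+M\Bigr)
\end{equation}
is $n^{-\Omega(1)}$. The \emph{window} consists of the times $t_{j+1}\le t<t_j$ and has length $(1+o(1))\eta N\ln n$. We write $\Eb$ for expectation that also averages uniformly over $t$ in the window.

For each $1\le\ell\le L$, sample edges $g_{\ell,1},\dots,g_{\ell,M}$ from $P(\cdot\mid\omega)$, and a set $\Pi^0_\ell$ containing each vertex of $F$ independently with probability $p$. Given $\omega$, these choices are independent of each other and of $g$. Define two subsets of $F$ by
\[
 \Pi_\ell=\Pi^0_\ell\cup\bigcup_{i\le M}(g_{\ell,i}\cap f),\qquad \widetilde\Pi_\ell=\Pi_\ell\cup\tau.
\]
By Lemma~\ref{lem:plant}, Lemma~\ref{lem:law}(c), and~\eqref{eq:small}, the conditional laws given $(\omega,g)$ satisfy
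\begin{equation}\label{eq:hidden}
 \KL\bigl((\Pi_1,\dots,\Pi_L)\,\big\|\,(\Pi^0_1,\dots,\Pi^0_L)\bigr)=o(1),
\end{equation}
uniformly in $(\omega,g)$.

For any data $\cD_t$ that include $\cF_t$, define the vector $b(\cD_t)$ by
\[
 b_u(\cD_t)=\one[u\in S_t]\,P(u\in f\mid\cD_t).
\]
A \emph{query} names a vertex and learns whether it lies in $F$. For a vertex of $S_t$ with $t\ge t_{j+1}$, this is the same as lying in $f$. We define the knowledge $\cO^\ell_t$ of observer $\ell$, for $t_{j+1}\le t\le t_j$, by induction on $\ell$. It consists of:
\begin{enumerate}
\item the history $\cF_t$, the sets $Y$ and $\Pi_\ell$, and $\cO^{\ell-1}_t$ if $\ell>1$;
\item its own \emph{initial queries}, drawn once as in Lemma~\ref{lem:pin} with $R=\lceil pN\rceil$;
\item its own \emph{running queries} so far. Between times $t$ and $t+1$ it makes at most one, choosing the vertex $v$ with probability $\frac{\ln n}N\sum_{m<\ell}b_v(\cO^m_t)$.
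\end{enumerate}
The probabilities in item 3 sum to at most $Ln(\ln n)/N\le1$. Let $\tO^\ell_t$ be the same data with $\Pi_\ell$ replaced by $\widetilde\Pi_\ell$. Neither version is told which elements of its set came from traces. Both versions increase with $t$. Suppressing $t$, write
\[
 b^\ell=b(\cO^\ell_t),\qquad \tb^\ell=b(\tO^\ell_t).
\]

Let $\Xi$ be the independent randomness used to draw all queries, and put
\[
 \cA_t=(f,\tau,\Pi_1,\dots,\Pi_L,\Xi,\cF_t),\qquad
 \cC_t=(\sigma'|_{S_t},\alpha,Z).
\]
The data $\cA_t$ determine every $\cO^\ell_t$ and $\tO^\ell_t$. The predictable part of $g$ is the vector
\[
 a_u=\one[u\in S_t\setminus f]\,P(u\in g\mid\cA_t).
\]

\subsection{Entropy}

Let $\|\cdot\|$ denote the Euclidean norm.

\begin{lemma}\label{lem:entropy}
For all $1\le\ell\le L$:
\begin{enumerate}
\item[(i)] $\Eb\|a\|^2=O(1)$;
\item[(ii)] $\Eb\|b^\ell-\tb^\ell\|^2=O(1)$;
\item[(iii)] $\Eb\sum_ub^m_u\,d(b^\ell_u,\tb^\ell_u)=o(1)$ for every $m<\ell$;
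\item[(iv)] $\nu_j\,\Eb\|b^\ell\|^2\le n^{-\Omega(1)}$;
\item[(v)] $I(F;\cC_t\mid\cD_t)=O(\mu_{j+1}^{-1}\ln n)$ whenever $t$ is in the window and $\cD_t$ includes $\cF_t$ and is determined by $\cA_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Two reference laws.} Let $Q$ be the law of $(\omega,\tau)$ in which $\omega\sim Q_0$ and $\tau$ is an independent uniform $j$-subset of $V$. Let $Q'$ be the law of $(\omega,g)$ given by
\[
 Q'(\omega,g)=\frac{Q_0(\omega)\,\one[g\text{ is red under }\sigma']}{\sum_e2^{-|e|}}.
\]
By~\eqref{eq:density} and Lemma~\ref{lem:law}(a), the corresponding marginals of $P$ have density at most $n^{O(1)}$ with respect to $Q$ and $Q'$. Extend both reference laws by $\Xi$ and by unplanted sets $\Pi_\ell=\Pi^0_\ell$. Then~\eqref{eq:hidden} gives
\begin{equation}\label{eq:budget}
 \KL(P\|Q)=O(\ln n),\qquad \KL(P\|Q')=O(\ln n).
\end{equation}

For $u\in S_t$, let $r_u(\cD_t)$ be $2N$ times the conditional probability, given $\cD_t$, that the next symbol is $(u,\text{red})$. Define $r^*_u(\cD_t)$ likewise for $(u,\text{blue})$. Under $Q$ and given $\cA_t$, these quantities would be $\one[u\notin f]$ and, for $u\notin f$, $1$. Under $Q'$ and given $(\cA_t,g)$, the second would be $\one[u\notin g]$ for $u\notin f$. Apply the chain rule to~\eqref{eq:budget}, exposing first $\cA_{t_{j+1}}$ (together with $g$ in the case of $Q'$) and then the symbols in order. Use~\eqref{eq:hellinger} at each step and divide by the length of the window. This gives
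\begin{gather}
 \Eb\sum_{u\in S_t}d\bigl(r_u(\cA_t),\one[u\notin f]\bigr)=O(1),\label{eq:red}\\
 \Eb\sum_{u\in S_t\setminus f}\Bigl[d\bigl(r^*_u(\cA_t),1\bigr)+d\bigl(r^*_u(\cA_t,g),\one[u\notin g]\bigr)\Bigr]=O(1).\label{eq:blue}
\end{gather}
If $\cD_t$ includes $\cF_t$ and is determined by $\cA_t$, then~\eqref{eq:red} and the convexity of $d$ give
\begin{equation}\label{eq:coarse}
 \Eb\sum_{u\in S_t}d\bigl(r_u(\cD_t),1-b_u(\cD_t)\bigr)=O(1).
\end{equation}

\emph{Part (i).} By convexity, the second term in~\eqref{eq:blue} may be replaced by $d(r^*_u(\cA_t),1-a_u)$. The triangle inequality gives $\Eb\sum_ud(1,1-a_u)=O(1)$. Now use~\eqref{eq:d-square}.

\emph{Parts (ii) and (iii).} Let $\kappa=(\tau,\tau\cap\Pi_\ell)$, so that $H(\kappa)=O(\ln n)$. The data $(\cO^\ell_t,\kappa)$ and $(\tO^\ell_t,\kappa)$ determine each other. Write $\hat b$ for their common vector $b(\cdot)$. Let $\cD_t$ be either $\cO^\ell_t$ or $\tO^\ell_t$. The decrements $H(\kappa\mid\cD_t)-H(\kappa\mid\cD_{t+1})$ sum to $O(\ln n)$ over the window. Each is at least the information about $\kappa$ in the next symbol, given $\cD_t$, so~\eqref{eq:hellinger} gives
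\[
 \Eb\sum_{u\in S_t}d\bigl(r_u(\cD_t,\kappa),r_u(\cD_t)\bigr)=O(1).
\]
Combine this with~\eqref{eq:coarse} for $\cD_t$ and for $(\cD_t,\kappa)$, and with~\eqref{eq:d-square}. We obtain $\Eb\|\hat b-b(\cD_t)\|^2=O(1)$. The two choices of $\cD_t$ give (ii).

Each decrement is also at least the information about $\kappa$ in the next running query of observer $\ell$. Its vertex is drawn with fresh randomness from a law determined by $\cD_t$. By~\eqref{eq:hellinger}, this information is at least
\[
 \frac{\ln n}N\,\E\sum_ub^m_u\,d\bigl(\hat b_u,b_u(\cD_t)\bigr).
\]
Hence $\Eb\sum_ub^m_u\,d(\hat b_u,b_u(\cD_t))=O(1/\ln n)$. The two choices of $\cD_t$ and the triangle inequality give (iii).

\emph{Part (iv).} Let $W$ record $Y$, the sets $\Pi_1,\dots,\Pi_\ell$, and the set of all vertices for which one of the first $\ell$ observers ever receives a positive answer. Write $|W|$ for the total size of these sets. Replaying the queries shows that $\cO^\ell_t$ is determined by $(\cF_t,\Xi,W)$.

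Compare the next symbol with its conditional law, given $\cF_t$, for a uniform coloring and a uniform vertex sequence. Under that law, $r_u=1$ for all $u\in S_t$. If we condition only on $\cF_t$, the relative entropies sum to $O(\ln n)$, by the second bound in~\eqref{eq:density} and Lemma~\ref{lem:law}(a). Conditioning also on $(\Xi,W)$ increases the sum by at most $I(\cF_{t_j};\Xi,W)\le H(W)$, since $\Xi$ is independent of the history. By convexity, the same bound holds when we condition on $\cO^\ell_t$. Thus~\eqref{eq:hellinger}, \eqref{eq:set-entropy}, \eqref{eq:coarse}, and~\eqref{eq:d-square} give
\[
 \Eb\|b^\ell\|^2=O(L+\E|W|).
\]
Since $\E\sum_{v\in F}b^m_v=\E\|b^m\|^2$, counting the sets and the positive answers gives
\[
 \E|W|=L\cdot O\Bigl(\frac1{\nu_{j+1}}+p\rho_{j+1}n+M+\ln^2n\sum_{m<\ell}\Eb\|b^m\|^2\Bigr).
\]
By induction on $\ell$, we have $\Eb\|b^\ell\|^2\le n^{o(1)}(\nu_{j+1}^{-1}+p\rho_{j+1}n+M)$. Now apply~\eqref{eq:small}.

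\emph{Part (v).} Under $Q$, the conditional law of $(\sigma'|_{S_t},\alpha)$ given $\cA_t$ depends only on $S_t$. By~\eqref{eq:budget} and the chain rule, its conditional law under $P$ has expected relative entropy $O(\ln n)$ with respect to this one. As $(F,\cD_t)$ is determined by $\cA_t$, it follows that $I(F;\sigma'|_{S_t},\alpha\mid\cD_t)=O(\ln n)$. Adding $Z$ contributes at most $H(Z)=O(\mu_{j+1}^{-1}\ln n)$.
\end{proof}

\subsection{The effect of disclosing a trace}

We measure the decrease caused by adding $\tau$ to $\Pi_\ell$ with the vector
\[
 h^\ell_u=\one[b^\ell_u\ge\tb^\ell_u]\,d(b^\ell_u,\tb^\ell_u).
\]
It is determined by $\cA_t$ and satisfies
\begin{equation}\label{eq:h}
 0\le h^\ell_u\le\min\{b^\ell_u,\,|b^\ell_u-\tb^\ell_u|\},\qquad b^\ell_u\le2h^\ell_u+2\tb^\ell_u .
\end{equation}

\begin{lemma}\label{lem:gain}
For every $\ell$, we have $\Eb\sum_{u\in g\setminus f}h^\ell_u\ge1/4-o(1)$.
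\end{lemma}

\begin{proof}
Fix $\ell$ and drop it from the notation. Let $c=b(\cO_t,\cC_t)$ and $\tilde c=b(\tO_t,\cC_t)$. No other part of the observer's data depends on its own initial queries. Lemma~\ref{lem:pin}, Lemma~\ref{lem:entropy}(v), and~\eqref{eq:small} therefore give, for every $t$ in the window,
\begin{equation}\label{eq:pinned}
 \E\sum_ud(c_u,b_u)+\E\sum_ud(\tilde c_u,\tb_u)=O\Bigl(\frac{\ln n}{p\mu_{j+1}}\Bigr)\le Mn^{-\Omega(1)}.
\end{equation}

An edge is a candidate visible at time $t$ exactly when it is active, its exposed vertices were shown red, and its vertices in $S_t$ are red under $\sigma'$. So $(\cF_t,\cC_t)$ determines the visible candidates. By Lemma~\ref{lem:law}(b), an observer who also knows $\cC_t$ is certain of two facts:
\begin{enumerate}
\item[(F1)] every visible candidate meets $f\cap S_t$;
\item[(F2)] a visible candidate that avoids $Y\cup Z$ and has $j$ vertices in a known subset of $f$ has no other vertex in $f$.
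\end{enumerate}
The edges $g,g_1,\dots,g_M$ are visible throughout the window. Define the \emph{private part} of each to be the set of its vertices that lie neither in $f$ nor in any of the other $M$ edges. Write $g^*$ for the private part of $g$.

\emph{Step 1: $\tb$ is small on $g^*$.} The set $\widetilde\Pi$ contains all $M+1$ traces. By (F2), $\tilde c$ vanishes on all the private parts, and there $\tb_u=d(\tilde c_u,\tb_u)$. The private parts are disjoint. Given $\omega$, the $M+1$ edges are independent and identically distributed, and $\tO_t$ depends on them symmetrically. Hence~\eqref{eq:pinned} gives
\begin{equation}\label{eq:post}
 \E\sum_{u\in g^*}\tb_u\le\frac1{M+1}\,\E\sum_ud(\tilde c_u,\tb_u)=o(1).
\end{equation}

\emph{Step 2: $b$ is large on $g^*\cup\tau$.} By (F1), $\sum_{u\in g}c_u\ge1$. By (F2) applied with $\Pi$, the vector $c$ vanishes on every $g_i\setminus f$. Therefore $\sum_{u\in g^*\cup\tau}c_u\ge1$.

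Put $x_u=P(u\in g\mid\omega)$. For $u\in f$ we have $x_u=O(\mu_j)\le1/M$. Except with probability $N\exp(-\ln^2n)$, every vertex with $x_u>(\ln^2n)/M$ lies in some $g_i$, and hence outside $g^*$. Given $\omega$, the edge $g$ is independent of $(b,c)$. Thus~\eqref{eq:pinned} gives
\[
 \E\sum_{u\in g^*\cup\tau}d(c_u,b_u)\le\frac{\ln^2n}M\,\E\sum_ud(c_u,b_u)+N^2\exp(-\ln^2n)=o(1).
\]
Since $c_u\le2b_u+2d(c_u,b_u)$, we obtain
\begin{equation}\label{eq:pre}
 \E\sum_{u\in g^*\cup\tau}b_u\ge\frac12-o(1).
\end{equation}

\emph{Step 3: $b$ is small on $\tau$.} Let $B=1/(\nu_j\ln n)$. Put $\phi=b$ if $\sum_{z\in f}b_z\le B$, and $\phi=0$ otherwise. We have $\Eb\sum_{z\in f}b_z=\Eb\|b\|^2$. By Lemma~\ref{lem:entropy}(iv) and Markov's inequality, $\phi=b$ with probability $1-o(1)$, on average over the window.

The vector $\phi$ is a function of $(f,\cF_t,\Pi_1,\dots,\Pi_L,\Xi)$; extend it by zero to arguments that cannot occur. By~\eqref{eq:hidden} and Pinsker's inequality, replacing every $\Pi_m$ by $\Pi^0_m$ changes the expectation of $\sum_{z\in\tau}\phi_z\le j$ by $o(1)$. Each $\Pi^0_m$ may be generated as the intersection of $F$ with an independent random subset of $V$. After fixing these subsets and $\Xi$, the vector is determined by $(f,\cF_t)$. Lemma~\ref{lem:law}(d) then gives
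\begin{equation}\label{eq:trace}
 \Eb\sum_{z\in\tau}b_z=O(\nu_jB)+o(1)=o(1).
\end{equation}

By~\eqref{eq:pre} and~\eqref{eq:trace}, $\Eb\sum_{u\in g^*}b_u\ge1/2-o(1)$. The lemma follows from~\eqref{eq:h} and~\eqref{eq:post}, since $g^*\subseteq g\setminus f$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:blocking}}

Let $h=h^1+\dots+h^L$. This vector is determined by $\cA_t$ and is supported on $S_t$. The definition of $a$ and Lemma~\ref{lem:gain} give
\[
 \Eb\langle a,h\rangle=\Eb\sum_{u\in g\setminus f}h_u\ge\frac L5 .
\]
By~\eqref{eq:h} and Lemma~\ref{lem:entropy}(ii), $\Eb\|h^\ell\|^2=O(1)$. For $m<\ell$, \eqref{eq:h} and Lemma~\ref{lem:entropy}(iii) give
\[
 \Eb\langle h^m,h^\ell\rangle\le\Eb\sum_ub^m_u\,d(b^\ell_u,\tb^\ell_u)=o(1).
\]
Hence $\Eb\|h\|^2=O(L)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:entropy}(i) now yield
\[
 \frac L5\le\sqrt{\Eb\|a\|^2}\,\sqrt{\Eb\|h\|^2}=O(\sqrt L),
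\]
with a constant that depends only on $C$ and $\delta$. Choosing first $L$ and then $n$ sufficiently large gives a contradiction. \qed

\end{document}
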